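\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\mathsf M}
\newcommand{\e}{\varepsilon}
\newcommand{\dq}[1]{\partial_t^{#1}}
\newcommand{\osct}{\operatorname{osc}^t}

\begin{document}

\title[Maximal regularity in time without convexity]{Maximal Regularity in Time for Fully Non-Linear Parabolic Equations Without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Calder\'on--Zygmund estimates for the time derivative of solutions of fully non-linear, uniformly parabolic equations with a time independent operator. They require no convexity, they hold up to the boundary of an arbitrary open set, and they depend on the operator only through its ellipticity constants.
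\end{abstract}
\subjclass[2020]{35B45, 35B65, 35D40, 35K55}
\keywords{Maximal regularity, Isaacs equations, difference quotients, rough domains}

\maketitle

\section{Introduction}

The subject of this paper is the Calder\'on--Zygmund problem for uniformly parabolic equations
\begin{equation}\label{eq:main}
u_t-F(D^2u,Du,x)=f(x,t)\quad\text{in }\Omega\times(0,T).
\end{equation}
We ask whether $f\in L^p$ forces $u_t\in L^p$ when $F$ is not convex and nothing quantitative is known about its dependence on $x$ or about the boundary of $\Omega$. We begin with the cases that are understood.

If $F$ is convex or concave, has small mean oscillation in $x$, and the boundary is smooth, the answer is positive \cite{Wang1,CKS,DKL}. Convexity can be relaxed to some extent \cite{KrylovBook}. In these results $u_t$ is estimated together with $D^2u$. That route is closed for a general $F$, because the Hessian can be unbounded even when $f=0$ \cite{NV}. What survives is the estimate of Lin and Wang \cite{Lin,Wang1}, which places the pointwise derivatives in $L^\e$ for a small $\e>0$ and does not show that the distribution $u_t$ is a function. There are also moduli of continuity for $u$ in terms of the integrability of $f$, see \cite{Wang2,dST} and the recent \cite{BOR}.

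The closest earlier work is by Chang-Lara and Kriventsov \cite{CLK}. For a general $F$ they proved, in the interior, that $u_t$ is H\"older continuous when $f$ is, and that $u$ is $C^\gamma$ in time for all $\gamma<1$ when $f$ is bounded. To our knowledge it has remained open whether $u_t$ is locally integrable for a merely continuous $f$, even away from the boundary. Maximal regularity without control of the Hessian is classical for gradient flows in $L^2$ \cite{Brezis,AH} and for symmetric Markov semigroups in $L^p$ \cite{Lamberton}, but \eqref{eq:main} has no comparable structure. The recent bounds for $u_t$ in \cite{LLYZ,LY} concern homogeneous degenerate equations.

Our main theorem answers the question. The exponent $p_0=p_0(n,\lambda,\Lambda)<n+1$ is the one from the generalized maximum principle, recalled in Theorem \ref{thm:classical}.

\begin{theorem}\label{thm:main}
Let $F$ be uniformly elliptic, satisfy the qualitative hypothesis \eqref{eq:H} of Section \ref{sec:prelim}, and have $F(0,0,x)=0$. Let $\Omega\subset\R^n$ be any bounded open set and let $f$ be bounded and continuous in $\Omega\times(0,T)$. Suppose that $u\in C(\overline\Omega\times[0,T])$ is a viscosity solution of \eqref{eq:main} which vanishes on the parabolic boundary. Then the distribution $u_t$ is a function and, for all $p,s\in(p_0,\infty)$,
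\[
\|u_t\|_{L^s(0,T;L^p(\Omega))}\leq C\|f\|_{L^s(0,T;L^p(\Omega))}.
\]
The constant depends only on $n,\lambda,\Lambda,p,s$ and $T$. It is independent of $T$ if $F$ does not depend on $Du$.
\end{theorem}

Theorem \ref{thm:local} gives a local version, valid in the interior and at the boundary, together with two endpoint results. If $f$ is bounded then $u_t$ is exponentially integrable. If $f$ is Dini continuous in time then $u_t$ is bounded.

Following \cite{CLK}, we work with the quotients
\[
\dq\tau u(x,t):=\frac{u(x,t)-u(x,t-\tau)}{\tau}
\]
through estimates that do not see the size of $u$. For the homogeneous estimate, Theorem \ref{thm:homogeneous}, we also borrow the idea of using a small amount of continuity of the quotients in $t$ to control those with a small step by those with a large step. In \cite{CLK} this continuity is a H\"older bound. We cannot count on such a bound, since $u_t$ may be unbounded and since the Krylov--Safonov estimate fails at the boundary of a general open set.

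Our substitute is Lemma \ref{lem:measure}: every \emph{sub}solution is Lipschitz in time in the sense of $L^\e$. The hypothesis is one-sided and the conclusion is two-sided. The lemma therefore applies to the positive and negative parts of a difference of solutions, extended by zero outside $\Omega$, and the boundary disappears from the problem. The local maximum principle turns the resulting $L^\e$ bounds into uniform ones, much as in the $C^{1,1}$ estimate for concave equations \cite[Chapter 6]{CC}.

For a rough $f$, the role of the diminish of oscillation is played by Lemma \ref{lem:step}. It says that the excess of $|\dq\tau u|$ over a given level can be brought down to the size of $f$ by raising the level. To prove it we compare with a homogeneous solution at each scale, as in \cite{CP}. We then iterate it with a stopping time argument in the style of Lerner \cite{Lerner}.

Two restrictions in Theorem \ref{thm:main} cannot be removed. The estimate fails for coefficients which are measurable in both $x$ and $t$, already for linear equations with $n=1$ and $p>3$ \cite{Krylov1D}. Some lower bound for $p$ is also needed: for $p<n$ and large $\Lambda/\lambda$, Pucci's examples \cite{Pucci} show that $\|f\|_{L^p}$ does not even control $u$. We do not determine the smallest admissible exponent.

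\subsection{Applications to equations with measurable coefficients}

Since \eqref{eq:H} leaves no trace in the constants, we can pass to operators which are only measurable in $x$. This covers the Isaacs equations of time homogeneous stochastic games with Borel coefficients. We use the notion of $L^p$-viscosity solution from \cite{CKS}.

\begin{corollary}\label{cor:measurable}
Let $F$ be uniformly elliptic and measurable in $x$, with $F(0,0,x)=0$. Let $\Omega$ be bounded and satisfy a uniform exterior cone condition, and let $f\in L^p(\Omega\times(0,T))$ with $p\in(p_0,\infty)$. Then \eqref{eq:main} has an $L^p$-viscosity solution $u$ which vanishes on the parabolic boundary and satisfies
\[
\|u_t\|_{L^p(\Omega\times(0,T))}\leq C(n,\lambda,\Lambda,p,T)\|f\|_{L^p(\Omega\times(0,T))}.
\]
If $F$ satisfies \eqref{eq:H}, then $u$ is the only $L^p$-viscosity solution with these boundary values. If $n=2$, then, with or without \eqref{eq:H}, $D^2u\in L^p(0,T;L^2_{\rm loc}(\Omega))$ and the equation holds almost everywhere.
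\end{corollary}

Uniqueness can fail for measurable coefficients \cite{Nadirashvili}, and in that generality we make no claim about other solutions. The last assertion illustrates how the estimate is used: once $u_t$ is as integrable as $f$, elliptic theory applies on almost every time slice. In contrast, with time dependent measurable coefficients, solutions in the plane can have an arbitrarily small H\"older exponent \cite{Silvestre}.

The homogeneous case has a consequence of its own. If $F=F(D^2u,x)$, $f=0$ and $u$ vanishes on $\partial\Omega\times(0,\infty)$, then Theorem \ref{thm:homogeneous} rescales to $|u_t|\leq Ct^{-1}\sup|u|$. For linear operators this is the inequality that characterizes bounded analytic semigroups on $C_0(\Omega)$. The generation theorems of \cite{Stewart,AS} rely on the continuity of the coefficients and on the regularity of the boundary, whereas here $C$ depends only on $n,\lambda,\Lambda$.

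\section{Preliminaries}\label{sec:prelim}

We write $z=(x,t)$ and use the centered cylinders
\[
Q_r(z):=B_r(x)\times(t-r^2,t+r^2),\qquad Q_r:=Q_r(0).
\]
These are the balls of the metric $\max(|x-x'|,|t-t'|^{1/2})$. For a cylinder $Q$ and $a>0$ we set
\[
\|h\|_{a,Q}:=\Big(\frac1{|Q|}\int_Q|h|^a\Big)^{1/a},\qquad
\osct_Qu:=\sup_{(x,t),(x,t')\in Q}|u(x,t)-u(x,t')|.
\]
When $a\leq1$, the power $\|\cdot\|_{a,Q}^a$ is subadditive. The maximal functions are $\M h(z):=\sup_{Q\ni z}\|h\|_{1,Q}$ and $\M_qh:=(\M|h|^q)^{1/q}$.

Fix $0<\lambda\leq\Lambda$. Let $\cM^+$ and $\cM^-$ be the supremum and the infimum of $M\mapsto\operatorname{tr}(AM)$ over $\lambda I\leq A\leq\Lambda I$. We call $F$ uniformly elliptic if, for all $x\in\R^n$,
\[
\cM^-(M-N)-\Lambda|\xi-\eta|\leq F(M,\xi,x)-F(N,\eta,x)\leq\cM^+(M-N)+\Lambda|\xi-\eta|.
\]
As in \cite{CLK}, we assume that for some finite $L$,
\begin{equation}\tag{H}\label{eq:H}
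|F(M,\xi,x)-F(M,\xi,y)|\leq L|x-y|(1+|M|+|\xi|).
\end{equation}
Universal constants are those that depend only on $n,\lambda,\Lambda$. No constant will depend on $L$ or on $\Omega$. Differential inequalities are understood in the viscosity sense, and we abbreviate
\[
\cP w:=w_t-\cM^+(D^2w)-\Lambda|Dw|.
\]

We need \eqref{eq:H} only for two standard facts, see \cite{IL,CIL,CKLS} and \cite[Section 2]{CLK}.
\begin{itemize}
\item If $u_1$ is a subsolution and $u_2$ is a supersolution of \eqref{eq:main}, with continuous right-hand sides $f_1$ and $f_2$, then $\cP(u_1-u_2)\leq f_1-f_2$.
\item The Dirichlet problem with continuous data is uniquely solvable in every cylinder whose base is bounded and satisfies a uniform exterior cone condition. This includes the intersection of a smooth bounded open set with a ball.
\end{itemize}

Given an open set $\Omega\subset\R^n$, we say that $u\in C(\overline Q)$ is an \emph{$\Omega$-solution} in $Q$ if it solves the equation in $Q\cap(\Omega\times\R)$ and does not depend on $t$ in $\overline Q\setminus(\Omega\times\R)$. In other words, its values on $\partial\Omega$ are stationary. The choice $\Omega=\R^n$ gives the interior problem.

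Let $u_1,u_2$ be $\Omega$-solutions in $Q$ that agree outside $\Omega\times\R$, and let $w=u_1-u_2$. Then for every $m\geq0$,
\begin{equation}\label{eq:kato}
\cP(\pm w-m)^+\leq|f_1-f_2|\quad\text{and}\quad\cP(|w|-m)^+\leq|f_1-f_2|\quad\text{in all of }Q.
\end{equation}
Indeed, a point where one of these functions is positive lies in $\Omega\times\R$, and there the first fact above applies. At a point where it vanishes, a test function $\psi$ touching from above has a minimum, so $\cP\psi\leq0$. In particular we may take for $u_2$ a time translate of $u_1$.

The next theorem gathers the classical estimates that we use.

\begin{theorem}\label{thm:classical}
There are universal exponents $p_0\in[\frac{n+2}2,n+1)$ and $\e\in(0,1)$ such that the following hold for $r\leq2$.
\begin{enumerate}
\item[(a)] Let $q\in(p_0,\infty)$ and $0\leq g\in L^q(Q_r)$. There is a strong solution $\varphi\geq0$ of $\cP\varphi=g$ in $Q_r$, continuous in $\overline{Q_r}$ and zero on the parabolic boundary, such that
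\[
r^{-2}\sup_{Q_r}\varphi+\|\varphi_t\|_{q,Q_{3r/4}}\leq C(q)\|g\|_{q,Q_r}.
\]
If $g$ is Lipschitz, then $\varphi$ is a classical solution in the interior.
\item[(b)] If $w\geq0$ and $\cP w\leq0$ in $Q_r$, then $\sup_{Q_{r/2}}w\leq C\|w\|_{\e,Q_r}$.
\item[(c)] Let $w_t-\cM^+(D^2w)\leq0$ in $Q_1$. Denote by $\Theta(x,t)$ the least $\Theta\geq0$ for which there is $\xi\in\R^n$ with
\[
w(y,t')\leq w(x,t)+\xi\cdot(y-x)+\Theta\big(|y-x|^2+t-t'\big)
\]
for all $(y,t')\in Q_1$ with $t'\leq t$. Then $\|\Theta\|_{\e,Q_{3/4}}\leq C\sup_{Q_1}|w|$.
\end{enumerate}
\end{theorem}

Part (a) is in \cite{CKS}, and its last sentence is in \cite{Wang2}. It also holds in larger cylinders, with a constant that depends on their size. Part (b) is the local maximum principle \cite{Wang1,IS}, which is valid for every positive exponent. The gradient term is removed by passing to $e^{-Ct}w^2$. Part (c) is the parabolic $W^{2,\e}$ estimate \cite{Wang1,Daniel}, after a covering argument.

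From now on $q\in(p_0,\infty)$ is fixed and constants may depend on it. Suppose that $\cP w\leq g$ in $Q_r$ with $0\leq g\in C(\overline{Q_r})$. By approximating $g$ from above we may treat it as Lipschitz. The function $\varphi$ from (a) then satisfies $\cP(w-\varphi)\leq0$. It follows that
\begin{align}
\sup_{Q_r}w&\leq Cr^2\|g\|_{q,Q_r}&&\text{if $w\leq0$ on the parabolic boundary,}\label{eq:abp}\\
\sup_{Q_{r/2}}w&\leq C\|w\|_{\e,Q_r}+Cr^2\|g\|_{q,Q_r}&&\text{if $w\geq0$.}\label{eq:lmp}
\end{align}

\section{Time Independent Right-Hand Side}

In this section we show that solutions of the autonomous problem are Lipschitz in time up to the boundary, whatever the boundary may be. Only the oscillation of the solution in time enters the estimate.

\begin{theorem}\label{thm:homogeneous}
Let $F$ be uniformly elliptic and satisfy \eqref{eq:H}, and let $\Omega$ be any open set. Let $v$ be an $\Omega$-solution in $Q_2$ whose right-hand side is continuous in $\Omega$ and independent of $t$. Then, with a universal constant,
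\[
\sup_{\tau\in(0,1/2]}\ \sup_{Q_1}|\dq\tau v|\leq C\osct_{Q_2}v.
\]
\end{theorem}

The following lemma supplies the continuity that the quotients need.

\begin{lemma}\label{lem:measure}
Let $r\leq2$ and let $w,g\in C(\overline{Q_r})$ satisfy $g\geq0$ and $\cP w\leq g$ in $Q_r$. Then for every $\tau\in(0,r^2/4]$,
\[
\|\dq\tau w\|_{\e,Q_{r/2}}\leq C\Big(r^{-2}\sup_{Q_r}|w|+\|g\|_{q,Q_r}\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be given by Theorem \ref{thm:classical}(a). Since
\[
\|\dq\tau\varphi\|_{\e,Q_{r/2}}\leq C\|\varphi_t\|_{q,Q_{3r/4}}\leq C\|g\|_{q,Q_r},
\]
we may replace $w$ by $w-\varphi$ and assume that $g=0$. After rescaling we have $r=1$, $|w|\leq1$ and $w_t-\cM^+(D^2w)\leq2\Lambda|Dw|$. Then
\[
(e^w)_t-\cM^+(D^2e^w)\leq e^w\big(2\Lambda|Dw|-\lambda|Dw|^2\big)\leq e\Lambda^2/\lambda=:C_1.
\]
So $\tilde w:=e^w-C_1t$ satisfies the hypothesis of Theorem \ref{thm:classical}(c), and $S:=\sup_{Q_1}|\tilde w|$ is universally bounded. Let $\Theta$ be the corresponding function. As $|\dq\tau w|\leq e(|\dq\tau\tilde w|+C_1)$, it is enough to estimate $\dq\tau\tilde w$.

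Take $z=(x,t)\in Q_{1/2}$ and $z'=(x,t-\tau)$. Both points lie in $Q_{3/4}$. The definition of $\Theta(z)$ gives
\[
\tilde w(z')-\tilde w(z)\leq\Theta(z)\tau.
\]
For the opposite inequality we let the paraboloid at $z'$ evolve forward in time. Let $\xi$ be its slope, put $\Theta':=\Theta(z')+32S$, and define
\[
\Psi(y,t'):=\tilde w(z')+\xi\cdot(y-x)+\Theta'|y-x|^2+2n\Lambda\Theta'(t'-t+\tau).
\]
Then $\Psi_t=\cM^+(D^2\Psi)$ and
\[
\Psi(y,t')\geq\tilde w(y,t-\tau)+32S|y-x|^2\qquad\text{for }y\in B_1,\ t'\geq t-\tau.
\]
Hence $\Psi\geq\tilde w$ at time $t-\tau$, and $\Psi\geq S$ where $|y-x|=1/4$. Comparison in $B_{1/4}(x)\times(t-\tau,t]$ gives $\tilde w(z)-\tilde w(z')\leq2n\Lambda\Theta'\tau$. Altogether,
\[
|\dq\tau\tilde w(z)|\leq C\big(1+\Theta(z)+\Theta(z')\big),
\]
and Theorem \ref{thm:classical}(c) finishes the proof.
\end{proof}

We now apply the lemma to the quotients themselves, in order to trade small steps for large ones.

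\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
Let $\omega:=\osct_{Q_2}v$ and let $d(z)$ be the parabolic distance from $z$ to the complement of $Q_2$. For $\tau_0>0$ define
\[
N:=\sup\big\{d(z)^2|\dq\tau v(z)|:\ z\in Q_2,\ \tau_0\leq\tau\leq d(z)^2/2\big\}.
\]
This is finite, since $N\leq4\omega/\tau_0$. As $d\geq1$ in $Q_1$, it suffices to prove that $N\leq C\omega$ independently of $\tau_0$.

Fix an admissible pair $z,\tau$, put $\rho:=d(z)/2$, and let $\kappa\in(0,1/4]$ be chosen below. If $\tau\geq\kappa\rho^2/2$, then $d(z)^2|\dq\tau v(z)|\leq8\omega/\kappa$. Otherwise choose $J\geq1$ so that
\[
\bar\tau:=2^J\tau\in[\kappa\rho^2/2,\kappa\rho^2).
\]
Let $\sigma$ be one of $\tau,2\tau,\dots,2^{J-1}\tau$. In $Q_\rho(z)$ we have $d\geq\rho$, and therefore $|\dq\sigma v|\leq N\rho^{-2}$. By \eqref{eq:kato} we also have $\cP(\pm\dq\sigma v)^+\leq0$ there. We apply Lemma \ref{lem:measure} to these two functions and use the identity
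\[
\dq\sigma v-\dq{2\sigma}v=\frac\sigma2\,\dq\sigma\dq\sigma v.
\]
The result is
\[
\|\dq\sigma v-\dq{2\sigma}v\|_{\e,Q_{\rho/2}(z)}\leq C\sigma N\rho^{-4}.
\]
The $\e$-th powers of these bounds form a geometric series. Adding them, and using $|\dq{\bar\tau}v|\leq\omega/\bar\tau$, we get
\[
\|\dq\tau v\|_{\e,Q_{\rho/2}(z)}\leq C\bar\tau N\rho^{-4}+C\omega/\bar\tau\leq C\rho^{-2}\big(\kappa N+\omega/\kappa\big).
\]
Since $\cP|\dq\tau v|\leq0$, Theorem \ref{thm:classical}(b) gives the same bound for $|\dq\tau v(z)|$.

In both cases $d(z)^2|\dq\tau v(z)|\leq C\kappa N+C\omega/\kappa$. We take the supremum and choose $\kappa$ with $C\kappa\leq1/2$.
\end{proof}

\section{Integrable Right-Hand Side}

We turn to right-hand sides that depend on time. We first prove the following local result, and then deduce Theorem \ref{thm:main} from the same pointwise bound.

\begin{theorem}\label{thm:local}
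Let $F$ be uniformly elliptic and satisfy \eqref{eq:H}, and let $\Omega$ be any open set. Let $f$ be bounded and continuous in $\Omega\times\R$ and zero elsewhere, and let $u$ be an $\Omega$-solution in $Q_2$ with right-hand side $f$.
\begin{enumerate}
\item[(a)] For $p\in(p_0,\infty)$,
\[
\|u_t\|_{L^p(Q_{1/2})}\leq C_p\big(\osct_{Q_2}u+\|f\|_{L^p(Q_2)}\big),
\]
where $C_p$ depends only on $n,\lambda,\Lambda,p$. Moreover $C_p\leq Cp$ for $p\geq n+1$.
\item[(b)] Let $\varpi(\sigma)$ be the supremum of $|f(x,t)-f(x,t')|$ over the points of $Q_2$ with $|t-t'|\leq\sigma$. Then
\[
\|u_t\|_{L^\infty(Q_{1/2})}\leq C\Big(\osct_{Q_2}u+\int_0^1\varpi(\sigma)\frac{d\sigma}\sigma\Big).
\]
\end{enumerate}
The constants $C$ are universal.
\end{theorem}

Expanding the exponential in (a) shows that, if $\osct_{Q_2}u+\sup|f|\leq1$, then $\int_{Q_{1/2}}e^{c|u_t|}\leq C$ for universal $c,C>0$.

In the next two statements $\Omega$ is smooth and bounded, $f\in C(\overline{Q_2})$, and $u$ is an $\Omega$-solution in $Q_2$. We fix $\tau\in(0,1/2]$ and put
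\[
U:=|\dq\tau u|.
\]
The size of the data in a cylinder $Q$ of radius $r$ is measured by
\[
\cD(Q):=\begin{cases}\inf_h\|f-h\|_{q,Q}&\text{if }r^2\geq4\tau,\\[2pt]
r^2\|\dq\tau f\|_{q,Q}&\text{if }r^2<4\tau,\end{cases}
\]
where $h=h(x)$ ranges over the continuous functions of $x$ alone. If $Q\subset Q_1$, then in either case
\begin{equation}\label{eq:D}
\cD(Q)\leq4\|f_\tau\|_{q,Q},\qquad f_\tau(x,t):=|f(x,t)|+|f(x,t-\tau)|.
\end{equation}

The main step is part (b) of the following lemma. The level $m$ appears in $m'$ with coefficient exactly one, so the losses add up instead of multiplying when the step is repeated.

\begin{lemma}\label{lem:step}
There is a constant $C_0$, depending only on $n,\lambda,\Lambda,q$, such that the following hold.
\begin{enumerate}
\item[(a)] $\|U\|_{\e,Q_1}\leq C_0\big(\osct_{Q_2}u+\cD(Q_2)\big)$.
\item[(b)] Let $Q=Q_r(z)\subset Q_1$ and $m\geq0$, and set
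\[
m':=m+C_0\big(\|(U-m)^+\|_{\e,Q}+\cD(Q)\big).
\]
Then $\|(U-m')^+\|_{\e,Q_{r/4}(z)}\leq C_0\cD(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first a cylinder $Q=Q_r(z)\subset Q_2$ with $r^2\geq4\tau$, and a continuous $h=h(x)$. Let $v$ solve the equation with right-hand side $h$ in $Q\cap(\Omega\times\R)$, with $v=u$ on the parabolic boundary of this set. Put $v=u$ in the rest of $\overline Q$. Then $v$ is an $\Omega$-solution in $Q$.

The difference $w:=u-v$ vanishes on the parabolic boundary of $Q$, and $\cP(\pm w)^+\leq|f-h|$ by \eqref{eq:kato}. Applying \eqref{eq:abp} and then Lemma \ref{lem:measure} to $(\pm w)^+$, we find
\begin{equation}\label{eq:w}
r^{-2}\sup_Q|w|+\|\dq\tau w\|_{\e,Q_{r/2}(z)}\leq C\|f-h\|_{q,Q}.
\end{equation}

To prove (a), take $Q=Q_2$. By Theorem \ref{thm:homogeneous} and \eqref{eq:w},
\[
\sup_{Q_1}|\dq\tau v|\leq C\osct_{Q_2}v\leq C\big(\osct_{Q_2}u+\|f-h\|_{q,Q_2}\big).
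\]
Now use $U\leq|\dq\tau v|+|\dq\tau w|$ together with \eqref{eq:w}, and take the infimum over $h$.

To prove (b), suppose first that $r^2\geq4\tau$. Since $h$ does not depend on $t$, \eqref{eq:kato} gives $\cP(|\dq\tau v|-m)^+\leq0$ in $Q_{r/2}(z)$. Moreover
\[
(|\dq\tau v|-m)^+\leq(U-m)^++|\dq\tau w|.
\]
Hence Theorem \ref{thm:classical}(b) and \eqref{eq:w} yield
\[
\sup_{Q_{r/4}(z)}|\dq\tau v|\leq m_h:=m+C\big(\|(U-m)^+\|_{\e,Q}+\|f-h\|_{q,Q}\big).
\]
Consequently $(U-m_h)^+\leq|\dq\tau w|$ in $Q_{r/4}(z)$, and by \eqref{eq:w},
\[
\|(U-m_h)^+\|_{\e,Q_{r/4}(z)}\leq C\|f-h\|_{q,Q}.
\]
The claim follows by letting $h$ run through a minimizing sequence.

If $r^2<4\tau$, no replacement is needed. By \eqref{eq:kato} we have $\cP(U-m)^+\leq|\dq\tau f|$ in $Q$. Then \eqref{eq:lmp} shows that $U\leq m'$ in $Q_{r/2}(z)$.
\end{proof}

Iterating the lemma gives a pointwise bound. The cubes $K$, their enlargements $K^*$ and the notion of a sparse family are defined in the appendix. We fix the side length $r_0:=1/(18\sqrt n)$. Every cube $K_0$ of side $r_0$ that meets $Q_{1/2}$ then has $K_0^*\subset Q_1$.

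\begin{corollary}\label{cor:sparse}
Let $K_0$ be a cube of side $r_0$ that meets $Q_{1/2}$. There is a sparse family $\cS$ of descendants of $K_0$ such that, almost everywhere in $K_0$,
\[
|\dq\tau u|\leq C\Big(\osct_{Q_2}u+\cD(Q_2)+\sum_{K\in\cS}\cD(K^*)\mathbf 1_K\Big).
\]
The family may depend on $\tau$, but the constant does not.
\end{corollary}

\begin{proof}
Part (b) of Lemma \ref{lem:step} is the hypothesis of Lemma \ref{lem:stopping}. Part (a) bounds $\|U\|_{\e,K_0^*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
It suffices to prove the bounds for $\dq\tau u$ in place of $u_t$, uniformly in $\tau\in(0,1/2]$.

We first reduce to a smooth domain. Exhaust $\Omega\cap B_3$ by smooth open sets $\Omega_k\Subset\Omega_{k+1}$. Take $\chi_k\in C_c(\Omega_k)$ with $0\leq\chi_k\leq1$ and $\chi_k=1$ on $\Omega_{k-1}$, and let
\[
\tilde u_k(x,t):=\chi_k(x)u(x,t)+(1-\chi_k(x))u(x,0).
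\]
The continuous function $u(x,t)-u(x,0)$ vanishes for $x\notin\Omega$, so $\tilde u_k\to u$ uniformly in $\overline{Q_2}$. Let $u_k$ solve the equation in $Q_2\cap(\Omega_k\times\R)$ with boundary values $\tilde u_k$, and put $u_k=\tilde u_k$ in the rest of $\overline{Q_2}$. By comparison, $u_k\to u$ uniformly.

The function $u_k$ is an $\Omega_k$-solution with the continuous right-hand side $\chi_{k+1}f$. Multiplication by $\chi_{k+1}$ increases neither the norms of $f$ nor $\varpi$. For each fixed $\tau$ the bounds pass to the limit in $k$. We may therefore assume that Corollary \ref{cor:sparse} applies to $u$. We cover $Q_{1/2}$ by boundedly many cubes of side $r_0$.

For (a), choose $q\in(p_0,p)$. We have $\cD(Q_2)\leq C\|f\|_{L^p(Q_2)}$. By \eqref{eq:D} and Lemma \ref{lem:duality}, the $L^p$ norm of the sum in Corollary \ref{cor:sparse} is at most
\[
C_p\|f_\tau\|_{L^p(Q_1)}\leq2C_p\|f\|_{L^p(Q_2)}.
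\]
For $p\geq n+1$ we can use a single $q\in(p_0,n+1)$, and the same lemma gives $C_p\leq Cp$.

For (b), take $q=n+1$ and let $r$ be the radius of $K^*$. If $r^2\geq4\tau$, the choice $h=f(\cdot,t_K)$, with $t_K$ the time at the center of $K$, gives $\cD(K^*)\leq\varpi(r^2)$. If $r^2<4\tau$, then $\cD(K^*)\leq r^2\varpi(\tau)/\tau$. Each point lies in at most one cube of each generation, and the radii $r_j\leq1$ of successive generations decrease by a factor of $8$. Since $\varpi$ is non-decreasing and subadditive,
\[
\cD(Q_2)+\sum_{K\in\cS}\cD(K^*)\mathbf 1_K\leq\varpi(4)+\sum_j\varpi(r_j^2)+C\varpi(\tau)\leq C\int_0^1\varpi(\sigma)\frac{d\sigma}\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $q$ with $p_0<q<\min(p,s)$. We write $C_T$ for constants that may also depend on $T$.

\emph{Step 1: approximation.} Exhaust $\Omega$ by smooth open sets $\Omega_k$. Take $f_k\in C_c(\Omega\times(0,T))$ with $|f_k|\leq|f|$ and $f_k\to f$ pointwise. Let $u_k$ solve the equation with right-hand side $f_k$ in $\Omega_k\times(0,\infty)$ with zero boundary values, and extend it by zero. By the maximum principle,
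\[
\sup_{\Omega\times(0,T)}|u-u_k|\leq\sup_{(\overline\Omega\setminus\Omega_k)\times(0,T)}|u|+C(\Omega,T)\|f-f_k\|_{L^{n+1}}\to0.
\]
Because $F(0,0,x)=0$, the function $u_k$ is an $\Omega_k$-solution in every cylinder of $\R^{n+1}$. It suffices to bound $\dq\tau u_k$ uniformly in $k$ and in $\tau\in(0,1/2]$. We drop the index $k$.

\emph{Step 2: a bound for $u$.} We claim that, for $z=(x,t)\in\R^n\times[0,T]$,
\begin{equation}\label{eq:sup}
\sup_{B_3(x)\times(-\infty,T+5]}|u|\leq C_T\M_qf(z).
\end{equation}
For $\theta\leq T+5$ let
\[
a(\theta):=\sup\big\{e^{-|y-x|}|u(y,t')|:\ y\in\R^n,\ t'\leq\theta\big\}.
\]
This is finite, and it vanishes for $\theta\leq0$. Fix $y\in\R^n$, $t'\in[0,\theta]$ and $\sigma\in(0,1)$. By \eqref{eq:kato}, $\cP|u|\leq|f|$. Let $\varphi$ be given by Theorem \ref{thm:classical}(a) for $|f|$ in $Q_1(y,t')$. In $B_1(y)\times(t'-\sigma,t']$ we compare $|u|-\varphi$ with the supersolution
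\[
(y',t'')\mapsto e^{|y-x|+1}\Big(a(\theta-\sigma)+a(\theta)\big(|y'-y|^2+C_1(t''-t'+\sigma)\big)\Big),
\]
where $C_1:=2(n+1)\Lambda$. Evaluating at $(y,t')$ gives
\[
e^{-|y-x|}|u(y,t')|\leq e\,a(\theta-\sigma)+eC_1\sigma a(\theta)+Ce^{-|y-x|}\|f\|_{q,Q_1(y,t')}.
\]
The cylinder $Q_1(y,t')$ is contained in $Q_R(z)$ for $R=|y-x|+T+6$. So the last term is at most
\[
Ce^{-|y-x|}R^{(n+2)/q}\M_qf(z)\leq C_T\M_qf(z).
\]
Choosing $\sigma$ with $eC_1\sigma\leq1/2$, we get $a(\theta)\leq2e\,a(\theta-\sigma)+C_T\M_qf(z)$. Finitely many iterations prove \eqref{eq:sup}.

\emph{Step 3: conclusion.} Cover $\R^n\times[0,T]$ by disjoint cubes $K_0$ of side $r_0$, each of which meets this strip. Apply Corollary \ref{cor:sparse} in the cylinder of radius $2$ around the center of each $K_0$. The union of the resulting families is a sparse family $\cS$. By \eqref{eq:sup} and \eqref{eq:D},
\[
|\dq\tau u|\leq C_T\M_qf+C\sum_{K\in\cS}\|f_\tau\|_{q,K^*}\mathbf 1_K\quad\text{a.e. in }\R^n\times[0,T].
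\]
Lemma \ref{lem:duality} bounds the norm of the right-hand side in $L^s_tL^p_x$ by $C_T\|f\|_{L^s_tL^p_x}$. This space is reflexive, so we may let $\tau\to0$.

Finally, if $F$ does not depend on $Du$, the rescaling $T^{-1}u(T^{1/2}x,Tt)$ preserves the ellipticity constants and reduces the statement to $T=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measurable}]
If $F$ is given only for $x\in\Omega$, extend it by $\lambda\operatorname{tr}M$. Let $F_k$ be mollifications of $F$ in $x$. They have the same ellipticity constants, they satisfy \eqref{eq:H}, and $F_k(0,0,x)=0$. Take $f_k\in C_c^\infty(\Omega\times(0,T))$ converging to $f$ in $L^p$, and let $u_k$ be the corresponding solutions with zero boundary values.

By the global continuity estimates and the stability theorem of \cite{CKS}, a subsequence of $u_k$ converges uniformly to an $L^p$-viscosity solution $u$. The estimate of Theorem \ref{thm:main} passes to the limit.

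Suppose that $F$ satisfies \eqref{eq:H}, so that we may take $F_k=F$. Let $\hat u$ be any $L^p$-viscosity solution with zero boundary values. Let $\varphi_k\geq0$ be the strong solution of $\cP\varphi_k=|f-f_k|$ in a cylinder containing $\overline\Omega\times[0,T]$, as in Theorem \ref{thm:classical}(a). Then $\hat u-\varphi_k$ is a subsolution and $\hat u+\varphi_k$ is a supersolution of the equation with right-hand side $f_k$. By comparison $|\hat u-u_k|\leq\varphi_k\to0$, so $\hat u=u$.

Now let $n=2$. By \cite[Theorem 1.1]{CLK}, $\partial_tu_k$ is locally H\"older continuous. Each slice $u_k(\cdot,t_0)$ is then a viscosity solution of
\[
F_k(D^2u_k,Du_k,x)=\partial_tu_k-f_k.
\]
To see this, add $\pm j(t-t_0)^2$ to a test function that touches the slice strictly. At the new contact point the time derivative of the test function equals $\partial_tu_k$, and we let $j\to\infty$.

In the plane such a slice is of class $C^2$, by \cite{Nirenberg} and the Schauder theory of \cite[Chapter 8]{CC}. It therefore solves a linear, uniformly elliptic equation with bounded measurable coefficients. The planar $W^{2,2}$ estimate for such equations \cite{Talenti} gives, for $\Omega'\Subset\Omega$,
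\[
\|D^2u_k(\cdot,t)\|_{L^2(\Omega')}\leq C(\Omega',\Omega)\big\|\,|u_k|+|\partial_tu_k|+|f_k|\,\big\|_{L^2(\Omega\times\{t\})}.
\]
Since $p>p_0\geq2$, the right-hand side is bounded in $L^p(0,T)$. Hence $D^2u\in L^p(0,T;L^2(\Omega'))$. An $L^p$-viscosity solution is twice differentiable almost everywhere and its pointwise derivatives satisfy the equation almost everywhere \cite{CKS}. These derivatives agree almost everywhere with the weak ones.
\end{proof}

\section{Appendix}

We prove here the two real variable lemmas used above. Both follow the pattern of \cite{Lerner}.

A \emph{cube} of side $r$ is a translate $K$ of $[0,r)^n\times[0,r^2)$. Its children are the $8^{n+2}$ cubes of side $r/8$ that partition it. Its descendants are $K$ itself, its children, their children, and so on. If $z_K$ is the center of $K$, we put
\[
K^*:=Q_{8\sqrt n\,r}(z_K),\qquad K^\circ:=Q_{2\sqrt n\,r}(z_K).
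\]
Since $K\subset Q_{\sqrt n\,r}(z_K)$, every proper descendant $K'$ of $K$ satisfies $(K')^*\subset K^\circ$. A family $\cS$ of cubes is \emph{sparse} if there are pairwise disjoint sets $G_K\subset K$, for $K\in\cS$, with $|G_K|\geq|K|/2$.

\begin{lemma}\label{lem:stopping}
Let $K_0$ be a cube and let $U\geq0$ be bounded and continuous in $K_0^*$. Suppose that each descendant $K$ of $K_0$ comes with a number $\cD_K\geq0$ such that, for every $m\geq0$,
\[
\|(U-m')^+\|_{\e,K^\circ}\leq C_0\cD_K,\qquad\text{where}\quad m'=m+C_0\big(\|(U-m)^+\|_{\e,K^*}+\cD_K\big).
\]
Then there is a sparse family $\cS$ of descendants of $K_0$ such that
\[
U\leq C\Big(\|U\|_{\e,K_0^*}+\sum_{K\in\cS}\cD_K\mathbf 1_K\Big)\quad\text{a.e. in }K_0,
\]
with $C$ depending only on $n,\e,C_0$.
\end{lemma}

\begin{proof}
We select cubes recursively and assign a level $m_K$ to each of them. We start with $K_0$ and $m_{K_0}=0$. Given a selected cube $K$, put
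\[
e_K:=\|(U-m_K)^+\|_{\e,K^*},\qquad m_K':=m_K+C_0(e_K+\cD_K).
\]
For a constant $\beta\geq C_0$ to be fixed, select the maximal proper descendants $K'$ of $K$ for which
\[
\|(U-m_K')^+\|_{\e,(K')^*}>\beta\cD_K,
\]
and set $m_{K'}:=m_K'$.

If $\cD_K=0$, the hypothesis shows that there are no such cubes. Otherwise, apply the weak $(1,1)$ inequality for $\M$ to $((U-m_K')^+)^\e\mathbf 1_{K^\circ}$. By the hypothesis it gives
\[
\sum|K'|\leq C(C_0/\beta)^\e|K|.
\]
We fix $\beta$ so that the right-hand side is at most $|K|/2$. The family $\cS$ of all selected cubes is then sparse, with $G_K=K\setminus\bigcup K'$. Almost every point belongs to only finitely many of its members.

Next we check that $e_{K'}\leq C\cD_K$. If $K'$ is a child of $K$, this follows from the hypothesis, because $(K')^*\subset K^\circ$ and these sets have comparable measure. Otherwise the parent $P$ of $K'$ fails the selection condition, and we use $(K')^*\subset P^*$ in the same way.

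Let $K_0\supset K_1\supset\dots\supset K_N$ be all the selected cubes that contain a point $z$. Every proper descendant of $K_N$ containing $z$ fails the selection condition. Since $U$ is continuous,
\[
U(z)\leq m'_{K_N}+\beta\cD_{K_N}=C_0\sum_{i=0}^N(e_{K_i}+\cD_{K_i})+\beta\cD_{K_N}\leq C_0e_{K_0}+C\sum_{i=0}^N\cD_{K_i}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:duality}
Let $1\leq q<p,s<\infty$, let $X=L^s(\R;L^p(\R^n))$, and let $\cS$ be a sparse family. Then
\[
\|\M_qh\|_X+\Big\|\sum_{K\in\cS}\|h\|_{q,K^*}\mathbf 1_K\Big\|_X\leq C(n,p,q,s)\|h\|_X.
\]
If $q<n+1\leq p=s$, the constant is at most $C(n,q)\,p$.
\end{lemma}

\begin{proof}
The operator $\M$ is dominated by the composition of the Hardy--Littlewood maximal operators in $t$ and in $x$. By the Fefferman--Stein inequality \cite{FS}, it is bounded on every mixed norm space with both exponents in $(1,\infty)$. Hence $\M_q$ is bounded on $X$ and $\M$ is bounded on the dual space $X'$. For $\psi\geq0$,
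\[
\sum_{K\in\cS}\|h\|_{q,K^*}\int_K\psi\leq C\sum_{K\in\cS}\int_{G_K}\M_qh\,\M\psi\leq C\|\M_qh\|_X\|\M\psi\|_{X'}.
\]
The first claim follows by duality. For the second, the norm of $\M$ on $L^{p/(p-1)}$ is at most $C(n)p$, while the norm of $\M_q$ on $L^p$ is bounded uniformly for $p\geq n+1$.
\end{proof}

\end{document}
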